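\documentclass[11pt,letterpaper]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{enumitem}
\usepackage[colorlinks,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{example}[theorem]{Example}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\g}{\mathfrak g}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\SO}{\operatorname{SO}}
\newcommand{\Sp}{\operatorname{Sp}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\eps}{\varepsilon}
\def\acts{\curvearrowright}

\title[Continuous Codimension One Actions]{Classification of Continuous Higher Rank Codimension One Actions}
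\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $G$ be a connected simple Lie group with finite center and real rank at least two. We show that if $G$ acts continuously, with discrete stabilizers, on a closed connected topological manifold $M$ of dimension $\dim(G)+1$, then $M$ has a finite equivariant cover $G/\Gamma\times S^1$, where $\Gamma$ is a cocompact lattice. Arosemena Serrato obtained this for $C^2$ actions.

For $C^2$ actions we also find the exact scope of the classification. It holds for a semisimple group with finite center and no compact factors if and only if the group has Property (T). In particular it holds for $\Sp(n,1)$, $n\geq 2$, and for $F_4^{-20}$.
\end{abstract}
\maketitle

\section{Introduction}

The Zimmer program \cite{Zim87} seeks to classify the actions of higher rank semisimple Lie groups, and of their lattices, on closed manifolds. Most of the progress, including the work of Brown, Fisher and Hurtado \cite{BFH22} on Zimmer's conjecture and that of Lee and Miller \cite{LM26} on measure preserving actions of Kazhdan groups, rests on the derivative cocycle. Much less is known for actions by homeomorphisms. In dimension one, Ghys \cite{Ghy99} found a finite orbit for every action on the circle of a lattice in a higher rank simple group, and Deroin and Hurtado \cite{DH20} showed that these actions are finite.

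An action of a Lie group $G$ on a manifold $M$ is \emph{locally free} if its stabilizers are discrete, and its \emph{codimension} is then $\dim(M)-\dim(G)$. An action of a cocompact lattice $\Gamma\leq G$ on the circle \emph{induces} a locally free codimension one action of $G$ on $(G\times S^1)/\Gamma$. A general codimension one action comes with no lattice and no map to $G/\Gamma$. Arosemena Serrato \cite{AS26} recently classified those of class $C^2$, for $G$ simple of higher rank. We remove the differentiability assumption.

\begin{theorem}\label{classification}
Let $G$ be a connected simple Lie group with finite center and real rank at least two. Let $G\acts M$ be a continuous locally free action on a closed connected topological manifold with $\dim(M)=\dim(G)+1$. Then there are a cocompact lattice $\Gamma\leq G$ and a finite $G$-equivariant covering $G/\Gamma\times S^1\to M$, where $G$ acts trivially on $S^1$. If the action is $C^r$, $1\leq r\leq\infty$, the covering can be taken $C^r$.
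\end{theorem}

The main step is the construction of an invariant measure.

\begin{theorem}\label{measure}
Every action as in Theorem \ref{classification} preserves a probability measure.
\end{theorem}

For induced actions, Theorems \ref{measure} and \ref{classification} are the theorems of Ghys and of Deroin and Hurtado respectively. We use both. What we prove is that every continuous action as above is induced.

The classification fails for the rank one groups without Property (T), see \cite[Section~1.2]{AS26}. This leaves out $\Sp(n,1)$, $F_4^{-20}$ and products of Kazhdan groups. Our second result settles these cases.

\begin{theorem}\label{kazhdan}
Let $G$ be a connected semisimple Lie group with finite center and no compact factors. Consider locally free codimension one actions of $G$ on closed connected manifolds.
\begin{enumerate}
\item If $G$ has Property (T), every such action of class $C^1$ is topologically conjugate to one induced from a $C^1$ action of a cocompact lattice on the circle.
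\item The conclusion of Theorem \ref{classification} holds for all such actions of class $C^2$ if and only if $G$ has Property (T).
\end{enumerate}
\end{theorem}

The first result in this direction is due to Stuck and Zimmer \cite[Theorem~5.1]{SZ94}, who treated smooth actions of Kazhdan semisimple groups under the assumption that there is an invariant probability measure. Arosemena Serrato studied split higher rank groups under a mixing hypothesis in \cite{AS25}, and obtained Theorems \ref{classification} and \ref{measure} for $C^2$ actions in \cite{AS26}. His proof uses Pesin theory and the Ledrappier--Young formula, which are not available for continuous actions. We do not use the results of \cite{AS26}, but we take two ideas from it, as indicated below. Related rigidity theorems are known for actions on circle bundles \cite{WZ01}, and for foliations with locally symmetric leaves which are assumed to have a transverse Lie structure \cite{MN25}.

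\subsection{Outline of the proof}

In both settings we construct a $G$-invariant foliation by curves transverse to the orbits. It is a Lie flow in the sense of Carri\`ere \cite{Car84}. The idea of looking for such a flow comes from \cite[Section~5]{AS26}. In Section \ref{horizontal section} we show that its leaves are circles, so that the action is induced.

\subsubsection{Continuous actions in higher rank}

Suppose there is no invariant measure, and let $A$ be a maximal split torus. In Section \ref{contraction section} we measure transverse intervals using a stationary measure, and show that typical small intervals are contracted along every direction of $A$. Contraction statements of this kind were proved by Deroin and Kleptsyn \cite{DK07} for $C^1$ foliations and by Deroin and Hurtado \cite{DH20} for induced actions.

In Section \ref{homoclinic section} we lift these intervals to arcs in $M$ whose images under $a\in A$ shrink to points as $a\to\infty$. Shadowing gives such arcs up to a drift in the centralizer of $A$. Since the modulus of continuity of the action is arbitrary, the errors which cause this drift need not be summable. The main new point is that the drift converges nonetheless. We prove this by comparing an $A$-orbit with its translates by root elements, at all scales. The arcs obtained are unique. They are permuted by $G$ because each root group commutes with a singular element of $A$, which is how equivariance of Pesin manifolds is proved in \cite[Section~3]{AS26}.

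\subsubsection{Differentiable actions of Kazhdan groups}

In codimension one, the derivative transverse to the orbits is the Jacobian, so its $L^1$ norm does not grow. The obstruction to an integrable invariant line field is therefore a cocycle with values in the tensor product of $\g$ with an isometric representation. In Section \ref{kazhdan section} we show that it vanishes, by an infinitesimal form of the boundary arguments of Mostow \cite{Mos73} and Pansu \cite{Pan89}.

\subsection{Limits of the classification}

\begin{example}\label{no T}
This construction is that of \cite[Section~1.2]{AS26}. If $G$ is as in Theorem \ref{kazhdan} and lacks Property (T), then $\g$ has a factor $\mathfrak{so}(n,1)$ or $\mathfrak{su}(n,1)$. The corresponding adjoint group has a cocompact lattice which maps onto $\Z$, see \cite{Mil76} and \cite{Kaz77}. Taking a product with cocompact lattices of the other factors, and lifting to $G$, we get a cocompact lattice of $G$ which maps onto $\Z$. Let it act on $S^1$ through an irrational rotation. The induced action is analytic and has no compact orbit.
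\end{example}

We do not classify actions of higher codimension. The next example, modeled on Inoue surfaces, shows that the critical codimension can be smaller than the critical dimension in Zimmer's conjecture.

\begin{example}
Let $G=\SO(n+2,\C)$ with $n\geq5$, and let $Q=(\C^*\times\SO(n,\C))\ltimes\C^n$ be the stabilizer of an isotropic line. Put
\[
\mathcal L=(\C^*\times\SO(n,\C)\times\SO(n))\ltimes(\C^n\oplus\R^n),
\]
where $\zeta\in\C^*$ acts by $\zeta$ on $\C^n$ and by $|\zeta|^{-2}$ on $\R^n$. Let $\mathcal O=\Z[\sqrt[3]2]$. Its complex and real embeddings make $(\langle\sqrt[3]2-1\rangle\times\SO(n,\mathcal O))\ltimes\mathcal O^n$ a cocompact lattice in $\mathcal L$. Let $\Lambda$ be a torsion free subgroup of finite index. Then $Q$ acts locally freely, with codimension $n$, on $W=\SO(n)\backslash\mathcal L/\Lambda$. So $G$ acts locally freely with codimension $n$ on $(G\times W)/Q$. This action has $G/Q$ as a factor, hence no invariant probability measure. In contrast, smooth actions of lattices of $G$ in dimension less than $2n$ are isometric \cite[Theorem~1.3]{ABZ24}.
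\end{example}

\tableofcontents

\section{Preliminaries}

\subsection{Lie groups}

Throughout, $G$ is connected and semisimple, with finite center and no compact factors. Its identity is denoted by $1$. Fix an Iwasawa decomposition $G=KAN$, with restricted root spaces $\g_\alpha$, and write $\alpha(a)$ for $\alpha(\log a)$. Let $Z$ be the centralizer of $A$ and $N^-$ the group opposite to $N$. Put $P=ZN$ and $P^-=ZN^-$. Let $A^+$ be the \emph{closed} positive Weyl chamber. For $p$ in a bounded subset of $P^-$ and $a\in A^+$, the elements $apa^{-1}$ form a bounded set.

The Cartan inner product on $\g$ defines a right invariant metric on $G$. We write $|g|$ for the distance from $g$ to $1$, and $B_R=\{g:|g|\leq R\}$. The group $Z$ acts on each $\g_\alpha$ by similarities. The root spaces generate $\g$, and $\bigcap_g\Ad(g)\mathfrak p^-=0$.

We give $P^-\backslash G$ its $K$-invariant probability measure. A Borel subset of $P^-\backslash G$ which is not conull has translates of arbitrarily small measure. This follows from the martingale convergence theorem applied to its Poisson integral, see \cite{Fur63}.

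For a simple root $\alpha$, the $P^-$-invariant subspace $(\g_\alpha+\mathfrak p^-)/\mathfrak p^-$ of $\g/\mathfrak p^-$ defines a $G$-invariant distribution $\mathcal D_\alpha$ on $P^-\backslash G$.

\subsection{Results used in the proofs}

\begin{theorem}\label{circle}
Let $\Gamma$ be a lattice in $G$.
\begin{enumerate}
\item \textup{(Ghys \cite{Ghy99})} If $G$ is simple of higher rank, every action of $\Gamma$ on $S^1$ by homeomorphisms has a finite orbit.
\item \textup{(Deroin--Hurtado \cite[Theorems~1.3 and 1.5]{DH20})} If $G$ is simple of higher rank, every such action has finite image, and every homomorphism $\Gamma\to\operatorname{Homeo}^+(\R)$ is trivial.
\item \textup{(Navas \cite{Nav02})} If $G$ has Property (T), every $C^2$ action of $\Gamma$ on $S^1$ has finite image.
\end{enumerate}
\end{theorem}

\begin{theorem}[Cowling \cite{Cow79}, see also \cite{Oh02}]\label{decay}
Let $G$ be simple of higher rank. There are $C,\chi>0$ such that $|\langle\pi(g)v,v\rangle|\leq Ce^{-\chi|g|}$ for every unitary representation $\pi$ without nonzero invariant vectors, every $K$-fixed unit vector $v$ and every $g\in G$.
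\end{theorem}

\begin{theorem}[Caron--Carri\`ere, see \cite{Car84}]\label{carriere}
Let a smooth closed connected manifold $F$ carry an oriented one-dimensional foliation with dense leaves. Suppose it is defined by smooth local submersions to a connected Lie group $L$ which differ by translations. Then $L$ is abelian and $F$ is a torus.
\end{theorem}

\begin{theorem}[Tits, Mostow, Pansu]\label{contact}
Let $G$ have Property (T). A smooth vector field on $P^-\backslash G$ whose flow preserves every $\mathcal D_\alpha$ is induced by an element of $\g$.
\end{theorem}

Indeed, the $\mathcal D_\alpha$ belonging to one simple factor generate the tangent bundle of the corresponding factor of $P^-\backslash G$. So the flow is a product, and we may take $G$ simple. In higher rank the flow preserves the fibrations generated by the $\mathcal D_\alpha$. It thus consists of continuous automorphisms of the Tits building, and these come from automorphisms of $\g$, see \cite{Tit74} and \cite[\S16]{Mos73}. In rank one it consists of quasiconformal maps of the boundary of a quaternionic or Cayley hyperbolic space, and these come from isometries \cite{Pan89}. See \cite{Yam93} for a local version.

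\subsection{Transversals}

From now on $G\acts M$ is a continuous locally free codimension one action on a closed connected topological manifold. Fix a metric $d$ on $M$.

\begin{definition}
A \emph{transversal} is a map $\sigma$ from an open interval to $M$ such that $(g,t)\mapsto g\sigma(t)$ is a local homeomorphism. We use the same word for its restrictions to compact intervals. It is a transversal \emph{at} $z$ if $0$ is interior to its domain and $\sigma(0)=z$.
\end{definition}

\begin{lemma}
There is a transversal at every $z\in M$.
\end{lemma}

\begin{proof}
By Tietze's theorem there is a continuous $F_0:M\to\g$ with $F_0(\exp(X)z)=X$ for small $X$. Let $F(y)=\int\varphi(h)F_0(hy)\,dh$, where $\varphi$ is a smooth probability density supported near $1$. Then $F(gy)$ is smooth in $g$, and its derivative in $g$ is continuous in $(g,y)$ and invertible at $(1,z)$. Let $S=F^{-1}(F(z))$. By the implicit function theorem with parameters, the action map $G\times S\to M$ is a local homeomorphism at $(1,z)$. So near $z$ the set $S$ is a Cartesian factor of a manifold. It is therefore a homology manifold, of dimension one, and hence a $1$-manifold \cite[\S V.16]{Bre97}.
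\end{proof}

For an interval $I\ni0$, let $\mathcal C(I)$ be the group of continuous maps $c:I\to G$ with $c(0)=1$. We write $c\sigma$ for the path $t\mapsto c(t)\sigma(t)$. It is a transversal if $\sigma$ is. If $\sigma$ and $\sigma'$ are transversals at the same point, there are unique germs at $0$ of a path $c$ with $c(0)=1$ and of a homeomorphism $f$ with $f(0)=0$ such that
\begin{equation}\label{change}
c(t)\sigma(t)=\sigma'(f(t)).
\end{equation}

\begin{lemma}\label{comparison}
For every $\delta>0$ there is $\eps>0$ with the following property. If $\sigma:I\to M$ is a path, $c\in\mathcal C(I)$, and both $\sigma$ and $c\sigma$ have diameter at most $\eps$, then $|c(t)|<\delta$ for all $t\in I$.
\end{lemma}

\begin{proof}
By compactness and the existence of transversals, there is $r_0>0$ such that $gz\neq z$ whenever $0<|g|\leq r_0$ and $z\in M$. We may assume $\delta\leq r_0$. Take $2\eps<\min\{d(gz,z):|g|=\delta,\ z\in M\}$. The two paths meet at $t=0$, so $d(c(t)\sigma(t),\sigma(t))\leq2\eps$. Hence $|c(t)|$ never equals $\delta$.
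\end{proof}

\section{Horizontal foliations}\label{horizontal section}

\begin{definition}
A \emph{horizontal atlas} is a family of transversals, defined on open intervals, such that:
\begin{enumerate}[label=(H\arabic*)]
\item their images cover $M$;
\item the family is invariant under $G$;
\item if $\sigma(t_0)=\sigma'(t_0')$ for two members, then the germs of $\sigma$ at $t_0$ and of $\sigma'$ at $t_0'$ differ by a reparametrization.
\end{enumerate}
\end{definition}

The charts $(g,t)\mapsto g\sigma(t)$ of a horizontal atlas have transition maps which are locally of the form $(g,t)\mapsto(g\gamma,f(t))$, with $\gamma$ constant. They define a $G$-invariant foliation by curves. Let $T$ be a leaf, with its leaf topology, and let $\Gamma=\{g\in G:gT=T\}$.

\begin{proposition}\label{induced}
Suppose $G$ has Property (T) and $G\acts M$ has a horizontal atlas. Then $T$ is a circle, $\Gamma$ is a cocompact lattice, and $M=(G\times T)/\Gamma$.
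\end{proposition}

\begin{proof}
The sets $GT'$, for $T'$ a leaf, are open, and any two are equal or disjoint. So the local homeomorphism $G\times T\to M$ is onto. Its fibers are the orbits of the free action $\gamma(g,y)=(g\gamma^{-1},\gamma y)$ of $\Gamma$. It is therefore a covering, and $\Gamma$, with the discrete topology, acts properly on $G\times T$. The closure $\overline\Gamma$ of $\Gamma$ in $G$ is cocompact, because $M$ maps onto $G/\overline\Gamma$. If $\Gamma$ is discrete, then $T$ is a fiber of this map, so it is compact and we are done.

Suppose instead that the identity component $L$ of $\overline\Gamma$ has dimension $k\geq1$. By properness $T$ is not compact, so $T\cong\R$. Let $\Lambda$ be the group of elements of $\Gamma\cap L$ which preserve the orientation of $T$. It is normal in $\Gamma$ and dense in $L$. The manifold $F=(L\times T)/\Lambda$ covers a fiber of $M\to G/\overline\Gamma$ with degree at most two, so it is closed.

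\smallskip
\emph{Step 1: smoothing $F$.} Choose a smooth function $\varphi\geq0$ on $L$ and a finite nonatomic measure $\theta$ on $T$, both with compact support. Do this so that the $\Lambda$-translates of $\{\varphi>0\}\times\operatorname{int}(\operatorname{supp}\theta)$ cover $L\times T$. For $h\in L$ put
\[
\theta_h=\sum_{\lambda\in\Lambda}\varphi(h\lambda^{-1})\,(\lambda^{-1})_*\theta .
\]
The sum is locally finite on $L\times T$. Each $\theta_h$ is a nonatomic Radon measure of full support, and $\theta_{h\lambda^{-1}}=\lambda_*\theta_h$. Fix $y_0\in T$ and use $(h,x)$, with $x=\int_{y_0}^y d\theta_h$, as coordinates of $(h,y)\in L\times T$. In these coordinates $\lambda$ acts by
\[
(h,x)\mapsto\Big(h\lambda^{-1},\ x+\int_{\lambda^{-1}y_0}^{y_0}d\theta_h\Big),
\]
which is smooth. So Theorem \ref{carriere} applies: $L$ is abelian and $F$ is a torus.

\smallskip
\emph{Step 2: $\Gamma$ acts on $\mathfrak l=\operatorname{Lie}(L)$ through an abelian group.} The group $\Pi=\exp^{-1}(\Lambda)\subseteq\mathfrak l$ is the fundamental group of $F$, so $\Pi\cong\Z^{k+1}$. It is dense in $\mathfrak l$ and $\Ad(\Gamma)$-invariant. The kernel of $\Pi\otimes\R\to\mathfrak l$ is a $\Gamma$-invariant line, and by density it lies in no proper rational subspace. The group $[\Gamma,\Gamma]$ fixes this line pointwise, and its fixed subspace is rational. So $[\Gamma,\Gamma]$ acts trivially on $\Pi$, and hence on $\mathfrak l$.

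\smallskip
\emph{Step 3: contradiction.} The argument is in the spirit of \cite{Wit90}. Let $R\leq G$ be the preimage of the Zariski closure of $\Ad(\Gamma)$. It normalizes $\mathfrak l$ and acts on it through an abelian group. By Chevalley's theorem $G/R$ is an orbit in a real projective space. This orbit is compact, so the split solvable group $AN$ has a fixed point in it. After translating $T$ we may thus assume $AN\leq R$.

Now $N=[AN,AN]$ centralizes $\mathfrak l$. So $\mathfrak l$ is an $A$-invariant subspace of the sum of the highest root spaces of the simple factors of $\g$. Choose a highest root $\delta$ with $\mathfrak l\cap\g_\delta\neq0$, and let $H_\delta\in\operatorname{Lie}(A)$ be dual to $\delta$. Let $\beta$ be a root with $\langle\beta,\delta\rangle<0$ and let $0\neq X\in\g_\beta$. By the representation theory of $\mathfrak{sl}_2$, $\ad X$ maps $\g_\delta$ injectively into $\g_{\delta+\beta}$, which meets $\mathfrak l$ trivially. So $X\notin\operatorname{Lie}(R)$. Thus $\ad H_\delta$ has no negative eigenvalue on $\operatorname{Lie}(R)$.

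The group $R/L$ contains the cocompact lattice $\overline\Gamma/L$, so it is unimodular. Hence $\ad H_\delta$ has trace zero on $\operatorname{Lie}(R)/\mathfrak l$. Since $N\leq R$, every $\g_\beta$ with $\langle\beta,\delta\rangle>0$ must lie in $\mathfrak l$, which forces $\beta=\delta$. So $\{\pm\delta\}$ is a component of the root system, and $\g$ has a factor $\mathfrak{so}(n,1)$. This contradicts Property (T).
\end{proof}

\begin{lemma}\label{cover}
In Proposition \ref{induced}, suppose the kernel $\Gamma_0$ of the action of $\Gamma$ on $T$ has finite index. Then the conclusion of Theorem \ref{classification} holds.
\end{lemma}

\begin{proof}
The covering is $G/\Gamma_0\times T\to M$. Suppose the action is $C^r$. Locally $T$ is parametrized by $c\sigma$, with $\sigma$ a $C^r$ arc transverse to the orbits and $c$ continuous. For $\lambda\in\Gamma_0$ the element $c(t)^{-1}\lambda c(t)$ fixes $\sigma(t)$. Since $(g,t)\mapsto g\sigma(t)$ is a local $C^r$ diffeomorphism, this element is a $C^r$ function of $t$. If $\lambda_1,\dots,\lambda_n$ generate $\Gamma_0$, the map $g\mapsto(g^{-1}\lambda_ig)_i$ is an immersion by the Borel density theorem. Hence $c$ is $C^r$, and $T$ is a $C^r$ circle transverse to the orbits.
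\end{proof}

\section{Transverse contraction}\label{contraction section}

In Sections \ref{contraction section} to \ref{classification section}, $G$ is simple of higher rank.

\begin{definition}
The \emph{transverse size} of a path $\sigma$, defined on a compact interval $I\ni0$, is
\[
\|\sigma\|=\inf_{c\in\mathcal C(I)}\diam(c\sigma).
\]
A point $z$ is \emph{contracting} if there is a transversal $\sigma$ at $z$ with $\|a\sigma\|\to0$ as $a\to\infty$ in $A^+$. It is \emph{regular} if $gz$ is contracting for Haar almost every $g\in G$.
\end{definition}

For $h$ in a bounded subset of $G$, $\|h\sigma\|$ tends to $0$ uniformly with $\|\sigma\|$. So the set of contracting points is $P^-$-invariant. By \eqref{change}, every sufficiently short transversal at a contracting point satisfies the condition in the definition. As $\|\cdot\|$ is upper semicontinuous, the set of contracting points is Borel.

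\subsection{The transverse measure}\label{transverse measure}

Let $\mu$ be a $P$-invariant probability measure on $M$, and put $\hat\mu=\int_Kk_*\mu\,dk$. We write $\asymp$ for equality up to a factor bounded away from $0$ and $\infty$. Since $g_*\mu$ depends only on $gP$, and $G$ acts smoothly on $G/P$,
\begin{equation}\label{harnack}
g_*\hat\mu\asymp\hat\mu\quad\text{uniformly for $g$ in a bounded set.}
\end{equation}

Take finitely many transversals defined on $(-2,2)$, and regard them as one map $\tau:\Theta\to M$ on a disjoint union of intervals. Let $\Theta_0\subset\Theta$ be the union of the copies of $[-1,1]$. By compactness we can choose $\tau$ so that
\[
z=h(z)\,\tau(t(z))\qquad\text{for all }z\in M,
\]
with $h:M\to G$ bounded and Borel, and $t:M\to\Theta_0$ Borel. Let $\tilde\mu$ be the pullback of $\hat\mu$ under the local homeomorphism $G\times\Theta\to M$. Define a measure on $\Theta$ by $\nu(J)=\tilde\mu(B_1\times J)$.

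A \emph{holonomy map} is a homeomorphism $f$ between open intervals of $\Theta$ such that $\gamma(t)\tau(t)=\tau(f(t))$ for some continuous $G$-valued $\gamma$. By second countability, countably many of them account for all their germs.

\begin{lemma}\label{density}
\begin{enumerate}
\item $\tilde\mu=\rho(g,t)\,dg\,d\nu(t)$, with $\rho\asymp1$ on each set $B_R\times\Theta$.
\item $t_*\mu\leq C\nu$ for some constant $C$.
\item Holonomy maps preserve the class of $\nu$. The Radon--Nikodym derivative $f'=d(f^{-1})_*\nu/d\nu$ satisfies
\[
\rho(g\gamma(t)^{-1},f(t))\,f'(t)=\rho(g,t)\quad\text{almost everywhere.}
\]
\end{enumerate}
\end{lemma}

\begin{proof}
The measure $\tilde\mu$ also satisfies \eqref{harnack}. So $\tilde\mu\asymp\int_{B_{R+1}}g_*\tilde\mu\,dg$. For $E\subseteq B_R$, the mass which the right side gives to $E\times J$ lies between $\operatorname{Haar}(E)\,\nu(J)$ and $\operatorname{Haar}(E)\,\tilde\mu(B_{2R+1}\times J)$. These are comparable, since finitely many translates of $B_1$ cover $B_{2R+1}$. This proves (1).

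If $h$ takes values in $B_R$, then
\[
t_*\mu(J)\leq\mu(B_R\tau(J))\leq\hat\mu(KB_R\tau(J))\leq\tilde\mu(KB_R\times J)\leq C\nu(J),
\]
which is (2). The map $(g,t)\mapsto(g\gamma(t)^{-1},f(t))$ commutes with the projection to $M$, so it preserves $\tilde\mu$. As $G$ is unimodular, (3) follows.
\end{proof}

For $g\in G$ and $z\in M$, let $f_{g,z}$ be the germ of holonomy which sends $t(z)$ to $t(gz)$ and has $\gamma(t(z))=h(gz)^{-1}gh(z)$. These germs form a cocycle. By compactness and Lemma \ref{density}, for each $R$ there are $\eps_R\in(0,1)$ and $C_R>1$ with the following property. If $|g|\leq R$, then $f_{g,z}$ is defined on $[t(z)-\eps_R,t(z)+\eps_R]$, and for every subinterval $J$,
\begin{equation}\label{lipschitz}
C_R^{-1}\nu(J)\leq\nu(f_{g,z}J)\leq C_R\,\nu(J).
\end{equation}

The Lebesgue differentiation theorem holds for every Radon measure on the line, with arbitrary intervals shrinking to a point. So there is a $G$-invariant set, conull for $\hat\mu$ and hence for $\mu$, on which
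\[
D(g,z)=\lim_{J\downarrow t(z)}\frac{\nu(f_{g,z}J)}{\nu(J)}
\]
exists for all $g$. It is a multiplicative cocycle. For each $g$ and $\hat\mu$-almost every $z$, Lemma \ref{density} gives
\begin{equation}\label{RN}
D(g,z)=\frac{\rho(gh(z),t(z))}{\rho(h(gz),t(gz))}\asymp\frac{\rho(gh(z),t(z))}{\rho(h(z),t(z))}=\frac{d(g^{-1})_*\hat\mu}{d\hat\mu}(z),
\end{equation}
with constants independent of $g$.

\subsection{Contraction on the closed Weyl chamber}

\begin{assumption}\label{no measure}
Until the end of Section \ref{homoclinic section}, the action $G\acts M$ has no invariant probability measure.
\end{assumption}

\begin{lemma}\label{moment}
There are $C,\chi>0$ with $\int D(a,z)^{1/2}\,d\mu(z)\leq Ce^{-\chi|a|}$ for all $a\in A^+$.
\end{lemma}

\begin{proof}
Consider the unitary representation of $G$ on $L^2(\hat\mu)$, twisted by the square root of the Radon--Nikodym derivative. A nonzero invariant vector $v$ would give a finite invariant measure $|v|^2\hat\mu$. So Theorem \ref{decay} applies to the constant function, and \eqref{RN} gives the estimate with $\hat\mu$ in place of $\mu$.

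For $k$ in a small neighborhood of $1$ in $K$ we have $k\in uP$, with $u$ in a bounded subset of $N^-$. Then $k_*\mu=u_*\mu$. Moreover
\[
D(a,uz)=D(aua^{-1},az)\,D(a,z)\,D(u,z)^{-1}\asymp D(a,z),
\]
uniformly in $a\in A^+$. Integrating over these $k$ proves the lemma.
\end{proof}

\begin{proposition}\label{contraction}
For $\mu$-almost every $z$, the point $z$ is contracting.
\end{proposition}

\begin{proof}
Let $A_\Z\cong\Z^r$ be the lattice of $A$ generated by the fundamental coweights, and let $A_\Z^+=A_\Z\cap A^+$. For $0<\eps<1$ put
\[
\vartheta_\eps(z)=\min\{\nu[t(z)-\eps,t(z)],\ \nu[t(z),t(z)+\eps]\}.
\]
For $\eps\leq\eps_{|b|}$, let $D_\eps(b,z)$ be the supremum of $\nu(f_{b,z}J)/\nu(J)$ over the intervals of positive measure with $t(z)\in J\subseteq[t(z)-\eps,t(z)+\eps]$. We claim that $\mu$-almost every $z$ has the following properties.
\begin{enumerate}[label=(\roman*)]
\item For each $b\in A_\Z^+\setminus\{1\}$ and all sufficiently small $\eps$,
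\[
\textstyle\prod_{j<n}D_\eps(b,b^jz)=O(e^{-\chi n|b|}).
\]
\item The point $t(z)$ is not an atom of $\nu$.
\item For each $\eps$, $\inf_{a\in A_\Z}(1+|a|)^{r+1}\vartheta_\eps(az)>0$.
\end{enumerate}

By Lemma \ref{moment} and the Borel--Cantelli lemma, the Birkhoff average of $\log D(b,\cdot)$ under $b$ is almost everywhere at most $-2\chi|b|$. The bounded functions $\log D_\eps(b,\cdot)$ decrease to $\log D(b,\cdot)$ as $\eps\to0$. Their Birkhoff averages are conditional expectations, so they decrease almost everywhere to that of $\log D(b,\cdot)$. This proves (i).

We have $\nu\{t(b^nz)\}=D(b^n,z)\,\nu\{t(z)\}\to0$, so (ii) follows from Poincar\'e recurrence.

In an interval $[p,p+\eps]$, the points $t$ with $\nu[t,p+\eps]\leq s$ form a set of measure at most $s$. The same holds for the points with $\nu[p,t]\leq s$. Covering $\Theta_0$ by such intervals and using Lemma \ref{density}(2), we get $\mu\{\vartheta_\eps\leq s\}\leq Cs/\eps$. Now (iii) follows from the $A$-invariance of $\mu$ and the Borel--Cantelli lemma.

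Fix $z$ with these properties. For every $\kappa>0$ there is a finite set $\mathcal F\subset A_\Z^+\setminus\{1\}$ such that each $a\in A_\Z^+$ lies within word distance $\kappa|a|+O(1)$ of some $b^n$, with $b\in\mathcal F$ and $n\geq0$. Join $1$ to $a$ by the chain $1,b,\dots,b^n$, followed by a shortest chain of generator steps from $b^n$ to $a$. Let $C_*$ be the constant in \eqref{lipschitz} for the generators and their inverses. Choose $\kappa$ so small that
\[
e^{-\chi n|b|}\,C_*^{\kappa|a|}=O(e^{-\chi|a|/2})
\]
and that all points $a'$ of the chain satisfy $|a'|\leq2|a|+O(1)$. Then choose $\eps$ so that (i) holds for all $b\in\mathcal F$, and so that the holonomy of every step is defined on intervals of radius $\eps$.

Let $J$ be a compact interval centered at $t(z)$, of radius less than $\eps$. Transport it along the chain by the successive holonomy maps, and call the image at $a'$ \emph{short} if it lies within distance $\eps$ of $t(a'z)$. Suppose the images preceding $a'$ are short. Then the image $J_{a'}$ is defined, and (i) and \eqref{lipschitz} give
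\begin{equation}\label{small mass}
\nu(J_{a'})\leq C'e^{-\chi|a'|/4}\,\nu(J),
\end{equation}
with $C'$ independent of $a$, $a'$ and $J$. By (ii) and (iii) we can choose $J$ so small that the right side is less than $\vartheta_\eps(a'z)$ for every $a'\in A_\Z$. Since $J_{a'}$ contains $t(a'z)$, it is then short as well. By induction, \eqref{small mass} holds along the whole chain.

Comparing \eqref{small mass} with (iii) for arbitrarily small $\eps$, we see that the length of $J_a$ tends to $0$ as $a\to\infty$ in $A_\Z^+$. Let $\sigma(s)=h(z)\tau(t(z)+s)$ for $t(z)+s\in J$. Then
\[
\|a\sigma\|\leq\diam\big(h(az)\tau(J_a)\big)\to0 .
\]
Every element of $A^+$ is within bounded distance of $A_\Z^+$, so $z$ is contracting.
\end{proof}

\begin{corollary}\label{some regular}
Every nonempty closed $G$-invariant set contains a regular point.
\end{corollary}

\begin{proof}
Since $P$ is amenable, the set carries a $P$-invariant probability measure $\mu$. Almost every $k\in K$ lies in $N^-P$, and the set of contracting points is $N^-$-invariant. So $\hat\mu$-almost every point is contracting. By \eqref{harnack} and Fubini's theorem, $\hat\mu$-almost every point is regular.
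\end{proof}

\section{Homoclinic transversals and proof of Theorem \ref{measure}}\label{homoclinic section}

\begin{definition}
A transversal $\sigma$, defined on a compact interval, is \emph{homoclinic} if $\diam(a\sigma)\to0$ as $a\to\infty$ in $A$. A germ is homoclinic if it has a homoclinic representative.
\end{definition}

A single element of $A$, possibly singular, is enough to determine such a transversal.

\begin{lemma}\label{unique}
Let $b\in A\setminus\{1\}$, let $\sigma:I\to M$ be a path and let $c\in\mathcal C(I)$. If $\diam(b^n\sigma)$ and $\diam(b^nc\sigma)$ tend to $0$ as $n\to\pm\infty$, then $c=1$.
\end{lemma}

\begin{proof}
By Lemma \ref{comparison}, $b^nc(t)b^{-n}\to1$ as $n\to\pm\infty$. In a basis of eigenvectors of $\Ad(b)$, conjugation by $b^n$ multiplies each entry of $\Ad(c(t))-\operatorname{Id}$ by the $n$th power of a positive number. So all these entries vanish. Thus $c(t)$ is central, and $c=1$ by continuity.
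\end{proof}

\subsection{Shadowing}

\begin{lemma}\label{shadowing}
There is $\eps_0>0$ with the following property. For every function $\eps:A\to(0,\eps_0]$ which tends to $0$ at infinity, there is a function $\eps':A\to(0,\infty)$ which tends to $0$ at infinity, such that the following holds. If $\sigma:I\to M$ satisfies $\|a\sigma\|<\eps(a)$ for all $a\in A$, then there are $\gamma\in\mathcal C(I)$ and $Z$-valued paths $m_a\in\mathcal C(I)$ with
\[
\diam(m_a\,a\gamma\sigma)\leq\eps'(a)\qquad\text{for all }a\in A.
\]
\end{lemma}

\begin{proof}
Choose $c_a\in\mathcal C(I)$ with $\diam(c_aa\sigma)<\eps(a)$, and put $\psi_a=c_aa$. Replacing $\sigma$ by $c_1\sigma$, we may assume $\psi_1=1$. All estimates below are uniform in $t\in I$. For $b\in A\cap B_1$, apply Lemma \ref{comparison} to the paths $b\psi_a\sigma$ and $\psi_{ba}\sigma$. It gives
\begin{equation}\label{pseudo}
\psi_{ba}=r_{b,a}\,b\,\psi_a,\qquad|r_{b,a}|\leq\delta(a).
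\end{equation}
Here the function $\delta$ depends only on $\eps$, it tends to $0$ at infinity, and $\sup\delta$ is as small as we wish if $\eps_0$ is small.

Fix $b\in B_1$ in the interior of $A^+$. The base points $\xi^+\in G/P$ and $\xi^-\in G/P^-$ are attracting fixed points of $b$ and $b^{-1}$ respectively. So there are closed balls $U^\pm$ around $\xi^\pm$, and $\theta<1$, such that every element close to $b^{\pm1}$ maps $U^\pm$ into itself with Lipschitz constant $\theta$. By \eqref{pseudo}, $\psi_a\psi_{b^{\mp n}a}^{-1}$ is a product of $n$ such elements. Hence the limits
\[
\xi_a^\pm=\lim_{n\to\infty}\psi_a\psi_{b^{\mp n}a}^{-1}\,\xi^\pm
\]
exist and are continuous in $t$. They do not change if $\xi^\pm$ is replaced by any sequence of points of $U^\pm$. The distance from $\xi_a^\pm$ to $\xi^\pm$ is $O(\sum_{n\geq1}\theta^n\delta(b^{\mp n}a))$. This is uniformly small and tends to $0$ as $a\to\infty$.

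Let $a'\in A\cap B_1$. Since $a'$ fixes $\xi^\pm$, \eqref{pseudo} shows that $\psi_{b^{\mp n}a}\psi_{b^{\mp n}a'a}^{-1}\,\xi^\pm\in U^\pm$. Therefore $\psi_{a'a}^{-1}\xi_{a'a}^\pm=\psi_a^{-1}\xi_a^\pm$. It follows that $\xi_a^\pm=\psi_a\xi_1^\pm$ for all $a\in A$.

The $G$-orbit of $(\xi^+,\xi^-)$ is open in $G/P\times G/P^-$, and its stabilizer is $Z$. Using a local section of the orbit map, write $(\xi_a^+,\xi_a^-)=s_a(\xi^+,\xi^-)$, with $s_a\in\mathcal C(I)$ and $s_a\to1$ as $a\to\infty$. Then $s_a^{-1}\psi_as_1$ takes values in $Z$. Put $\gamma=s_1^{-1}$ and $m_a=s_a^{-1}\psi_as_1a^{-1}$. Then $m_aa\gamma\sigma=s_a^{-1}\psi_a\sigma$. The diameter of this path tends to $0$ at a rate which depends only on $\eps$.
\end{proof}

\subsection{Convergence of the drift}

\begin{proposition}\label{drift}
If $z$ is regular, then for almost every $g\in G$ there is a homoclinic transversal at $gz$.
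\end{proposition}

\begin{proof}
Let $\sigma$ be a transversal at $z$. For almost every $g$, the points $wgz$ are contracting for all $w$ in a set of representatives of the Weyl group. For such $g$ and every sufficiently short interval $I$ around $0$, $\|ag\sigma|_I\|$ is less than $\eps_0/2$ and tends to $0$ as $a\to\infty$ in $A$. By Egorov's theorem, almost all of $G$ is covered by countably many measurable sets $E$ of the following kind. There are a compact interval $I$ around $0$, and a function $\eps$ as in Lemma \ref{shadowing}, with
\[
\|ag\sigma|_I\|<\eps(a)\qquad\text{for all }g\in E,\ a\in A.
\]

Fix such a set $E$, and fix a basis of each root space. By Fubini's theorem and the Lebesgue density theorem, for almost every $g\in E$ and every basis vector $X$, the set
\[
\mathcal S_X=\{s\in(0,1]:\exp(sX)g\in E\}
\]
has right density one at $0$. Fix such a $g$. There is $\eta>0$ such that each $\mathcal S_X$ meets $[\eta x,x]$ for all $x\in(0,1]$. Lemma \ref{shadowing}, applied to $g\sigma|_I$, gives a transversal $\sigma_0=\gamma g\sigma|_I$ at $gz$ and $Z$-valued paths $m_a$ with $\diam(m_aa\sigma_0)\to0$. We will show that $m_a$ converges uniformly on $I$ as $a\to\infty$.

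Let $X\in\g_\alpha$ be a basis vector and let $s\in\mathcal S_X$. Apply Lemma \ref{shadowing} to $\exp(sX)g\sigma|_I$. We get a path $w_s:I\to G$ with $w_s(0)=\exp(sX)$, and $Z$-valued paths $m_a^s\in\mathcal C(I)$, such that
\[
\diam(m_a^s\,aw_s\sigma_0)\leq\eps'(a).
\]
Note that $w_s$ does not depend on $a$, and that $\eps'$ does not depend on $s$.

Suppose $se^{\alpha(a)}\leq1$. Then $u=\exp(se^{\alpha(a)}X)$ lies in a fixed compact set, so $um_aa\sigma_0$ also has small diameter. It agrees with $m_a^saw_s\sigma_0$ at $t=0$. By Lemma \ref{comparison},
\begin{equation}\label{two flats}
(m_a^sa)\,w_s\,(m_aa)^{-1}u^{-1}\to1\qquad\text{as }a\to\infty,
\end{equation}
uniformly in $t\in I$ and in the $s\in\mathcal S_X$ with $se^{\alpha(a)}\leq1$.

Choose a system of positive roots containing $\alpha$, with unipotent groups $N_1$ and $N_1^-$. On the open cell $\Omega=N_1^-ZN_1$, let $\ell(n^-mn)\in\g_\alpha$ be the $\g_\alpha$-component of $\log n$. The cell is invariant under left and right multiplication by $Z$, and
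\[
\ell(m'xm^{-1})=\Ad(m)\,\ell(x)\qquad\text{for }m,m'\in Z,\ x\in\Omega.
\]
Since $G$ has higher rank, we can let $a\to\infty$ inside $\ker\alpha$. Then \eqref{two flats} shows that $w_s$ takes values in $\Omega$. Put $W_s=\ell(w_s)/s$, a continuous map $I\to\g_\alpha$. Applying $\ell$, we deduce from \eqref{two flats} that
\begin{equation}\label{key}
\Ad(m_a)W_s=X+\frac{o(1)}{se^{\alpha(a)}}\qquad\text{as }a\to\infty,
\end{equation}
with the same uniformity.

First take $a\to\infty$ in $\ker\alpha$. Then $\Ad(m_a)W_s\to X$ for each $s\in\mathcal S_X$. The map $\Ad(m_a(t))$ is a similarity of $\g_\alpha$, so its ratio has a finite positive limit. Since $\Ad(m_a)(W_s-W_{s'})\to0$, the function $W_s=W$ does not depend on $s$.

Next take any $a$ with $\alpha(a)\geq0$, and choose $s\in\mathcal S_X$ with $\eta\leq se^{\alpha(a)}\leq1$. Then \eqref{key} shows that $\Ad(m_a)W\to X$, uniformly on $I$, as $a\to\infty$ in the half-space $\{\alpha\geq0\}$. As $X$ runs through the basis of $\g_\alpha$, the corresponding vectors $W(t)$ form a basis for each $t$. Hence $\Ad(m_a)|_{\g_\alpha}$ converges uniformly on $I$ to an invertible limit as $a\to\infty$ in this half-space.

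The same is true of $\Ad(m_a)|_{\g_{-\alpha}}$ in the half-space $\{\alpha\leq0\}$. The Killing form identifies $\g_{-\alpha}$ with the dual of $\g_\alpha$, so $\Ad(m_a)|_{\g_\alpha}$ converges there too. The two limits agree, because both half-spaces contain the unbounded set $\ker\alpha$.

The root spaces generate $\g$, so $\Ad(m_a)$ converges uniformly on $I$ as $a\to\infty$ in $A$. Since $\Ad:G\to\Ad(G)$ is a covering and $m_a(0)=1$, the paths $m_a$ converge uniformly to a $Z$-valued path $m_\infty\in\mathcal C(I)$. Finally,
\[
a\,m_\infty\sigma_0=(m_\infty m_a^{-1})\,m_aa\sigma_0,
\]
so $m_\infty\sigma_0$ is homoclinic.
\end{proof}

\subsection{Equivariance}

Call a germ $\sigma$ of a transversal \emph{horizontal} if $g\sigma$ is homoclinic for almost every $g\in G$. This notion is $G$-invariant. By \eqref{change} and Lemma \ref{unique}, two horizontal germs at the same point differ by a reparametrization.

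\begin{lemma}\label{germ}
At every regular point $z$ there is a horizontal germ. It has a representative $\sigma:I\to M$, with $I$ compact, such that $g\sigma$ is homoclinic for all $g$ in a set $E_0\subseteq G$ of positive measure.
\end{lemma}

\begin{proof}
Fix a transversal $\sigma_1$ at $z$. By Proposition \ref{drift}, \eqref{change} and Lemma \ref{unique}, for almost every $g$ there is a unique germ of a path $\gamma_g$, with $\gamma_g(0)=1$, such that $g\gamma_g\sigma_1$ is homoclinic.

Let $u\in\exp(\g_\alpha)$, and choose $b\in\ker\alpha\setminus\{1\}$. Since $u$ commutes with $b$, both $ug\gamma_g\sigma_1$ and $ug\gamma_{ug}\sigma_1$ shrink under $b^n$ as $n\to\pm\infty$. By Lemma \ref{unique}, $\gamma_{ug}=\gamma_g$ whenever both are defined.

The elements $h$ such that $\gamma_{hg}=\gamma_g$ for almost every $g$ form a subgroup. It contains every $\exp(\g_\alpha)$, so it is $G$. The set $\{(g,g'):\gamma_g=\gamma_{g'}\}$ is a countable union of projections of Borel subsets of the spaces $G\times G\times\mathcal C([-1/n,1/n])$, so it is measurable. By Fubini's theorem, $\gamma_g$ equals one germ $\gamma$ for almost every $g$. Then $\gamma\sigma_1$ is horizontal. The last assertion holds with $I=[-1/n,1/n]$ for some $n$.
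\end{proof}

\begin{lemma}\label{all regular}
Every point of $M$ is regular.
\end{lemma}

\begin{proof}
For $y\in M$, let $E_y\subseteq P^-\backslash G$ be the set of cosets $P^-g$ such that $gy$ is contracting. Then $E_{hy}=E_yh^{-1}$, and $y$ is regular exactly when $E_y$ is conull.

Let $z$ be regular, with $\sigma$, $I$ and $E_0$ as in Lemma \ref{germ}. For $g\in E_0$ and $t$ interior to $I$, the point $g\sigma(t)$ is contracting. So $E_{h\sigma(t)}$ contains the image of $E_0h^{-1}$. Hence the measure of $E_y$ is locally bounded away from $0$ on the open invariant set $G\sigma(\operatorname{int}I)$.

As $z$ ranges over the regular points, these open sets cover $M$. Indeed, the complement of their union is closed and invariant and has no regular point, so it is empty by Corollary \ref{some regular}. By compactness, the measure of $E_y$ has a positive lower bound on $M$. So no $E_y$ has translates of arbitrarily small measure, and every $E_y$ is conull.
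\end{proof}

\subsection{Proof of Theorem \ref{measure}}

Suppose Assumption \ref{no measure} holds. Let $z\in M$. By Lemma \ref{all regular} we can take $\sigma$, $I$ and $E_0$ as in Lemma \ref{germ}. Let $t_0$ be interior to $I$, and let $\sigma'$ be the germ of $t\mapsto\sigma(t_0+t)$. The point $\sigma(t_0)$ is also regular, so by \eqref{change} it has a horizontal germ of the form $c\sigma'$. For almost every $g\in E_0$, both $g\sigma'$ and $gc\sigma'$ are homoclinic. Lemma \ref{unique} gives $c=1$. So the germ of $\sigma$ at every interior point of $I$ is horizontal.

Thus the transversals all of whose germs are horizontal form a horizontal atlas. By Proposition \ref{induced}, the action is induced from an action of a cocompact lattice on the circle. By Theorem \ref{circle}(1) the latter has a finite orbit. So $G$ has a compact orbit in $M$, and this orbit carries an invariant probability measure. This contradicts Assumption \ref{no measure}. \qed

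\section{Proof of Theorem \ref{classification}}\label{classification section}

This section follows the plan of \cite[Theorem~5.1]{SZ94}, with arguments which are valid for continuous actions.

\begin{lemma}\label{compact orbit}
The action has a compact orbit.
\end{lemma}

\begin{proof}
By Theorem \ref{measure} there is an ergodic $G$-invariant probability measure $\mu$. Apply Section \ref{transverse measure} to it. Now $\rho$ is constant, so holonomy maps preserve $\nu$.

Suppose $\nu$ has no atoms. Let $\phi:\Theta\to\R$ be a primitive of $\nu$ on each component. There is a unique isometry $\beta(g,z)$ of $\R$ which has the same orientation as $f_{g,z}$ and satisfies $\phi\circ f_{g,z}=\beta(g,z)\circ\phi$. This is a Borel cocycle. It takes values in a countable group $\Lambda$ of isometries, since countably many holonomy maps account for all germs.

The discrete group $\Lambda$ is amenable and $G$ has Property (T). So $\beta$ is cohomologous to a cocycle with values in a finite subgroup $\Lambda_0$, see \cite[Theorem~9.1.1]{Zim84}. That is, $\lambda(gz)\beta(g,z)\lambda(z)^{-1}\in\Lambda_0$ almost everywhere, for some measurable $\lambda:M\to\Lambda$. Since $\phi(t(gz))=\beta(g,z)\phi(t(z))$, the finite set $\Lambda_0\lambda(z)\phi(t(z))$ is an invariant function of $z$. By ergodicity it is constant. So $\phi\circ t$ takes only countably many values on a conull set. This is impossible, because $t_*\mu\leq C\nu$ and $\phi_*\nu$ has no atoms.

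Hence $\nu$ has an atom, and some orbit $Gz$ has positive measure. The stabilizer $\Gamma_z$ is then a lattice. No conjugate of it meets $B_{r_0}\setminus\{1\}$, with $r_0$ as in the proof of Lemma \ref{comparison}. So $G/\Gamma_z$ has finite volume and injectivity radius bounded below, and it is compact.
\end{proof}

Let $Gz$ be compact, so that $\Gamma_z$ is a cocompact lattice. Let $\sigma$ be a transversal at $z$. By \eqref{change}, each $\lambda\in\Gamma_z$ determines germs with
\[
\varrho_t(\lambda)\,\sigma(t)=\sigma(f_\lambda(t)),\qquad\varrho_0(\lambda)=\lambda,\quad f_\lambda(0)=0,
\]
and $\lambda\mapsto f_\lambda$ is a homomorphism. Let $\Gamma_z^+$ be the subgroup, of index at most two, on which $f_\lambda$ is increasing.

\begin{lemma}\label{stability}
There is a transversal at $z$ which is fixed pointwise by $\Gamma_z^+$.
\end{lemma}

\begin{proof}
The group of germs of increasing homeomorphisms of $(\R,0)$ is left-orderable, see \cite{Man15}. A countable left-orderable group embeds in $\operatorname{Homeo}^+(\R)$. So by Theorem \ref{circle}(2), $f_\lambda$ is the identity germ for every $\lambda\in\Gamma_z^+$.

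The group $\Gamma_z^+$ is finitely presented. So for small $t$, the values of $\varrho_t$ on a finite generating set define a homomorphism $\Gamma_z^+\to G$, whose image fixes $\sigma(t)$. By Weil's local rigidity theorem \cite{Wei62}, every homomorphism near the inclusion is conjugate to it by an element near $1$. By Borel density this element is unique, and so it depends continuously on the homomorphism. Thus $\varrho_t(\lambda)=c(t)^{-1}\lambda c(t)$ on the generators, with $c$ continuous and $c(0)=1$. The transversal $c\sigma$ is fixed pointwise.
\end{proof}

\begin{proof}[Proof of Theorem \ref{classification}]
Let $Gz$ be a compact orbit, and put $\Delta=\Gamma_z^+$. Every fixed point $y$ of $\Delta$ has a compact orbit. Whether an element of $\Delta$ preserves the transverse orientation at $y$ is a locally constant function of the fixed point $y$. So the set $Y$ of fixed points with $\Delta\leq\Gamma_y^+$ is closed. The set $GY$ is the image of $G/\Delta\times Y$, so it is compact. By Lemma \ref{stability} it is open. Hence $GY=M$.

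Consider the family of transversals which are fixed pointwise by some cocompact lattice. It satisfies (H1) and (H2). Let $\sigma$ and $\sigma'$ be two members at the same point $y$, and let $c$ be as in \eqref{change}. The two lattices have finite index in $\Gamma_y$, so their intersection is a lattice. For each of its finitely many generators $\lambda$, uniqueness in \eqref{change} gives $\lambda c\lambda^{-1}=c$ near $0$. By Borel density $c(t)$ is central for small $t$, so $c=1$. This is (H3).

The theorem now follows from Proposition \ref{induced}, Theorem \ref{circle}(2) and Lemma \ref{cover}.
\end{proof}

\section{Proof of Theorem \ref{kazhdan}}\label{kazhdan section}

By Example \ref{no T}, we may assume that $G$ has Property (T).

\subsection{A linear rigidity lemma}

\begin{lemma}\label{linear}
Let $\mathcal B$ be a real Banach space. Let $S:G\to\g\otimes\mathcal B$ be a continuous map with
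\[
\sup_{h\in B_1,\ g\in G}\|S(hg)-\Ad(h)S(g)\|<\infty .
\]
Then there is $s\in\g\otimes\mathcal B$ such that, for each $g\in G$ and each $H$ in the open positive chamber of $\operatorname{Lie}(A)$,
\[
\|S(e^{tH}g)-\Ad(e^{tH}g)s\|=O(1+t)\qquad\text{for }t\geq0 .
\]
\end{lemma}

\begin{proof}
The hypothesis extends to $h$ in any bounded set. Put $F(a,g)=\Ad(a^{-1})S(ag)$. For $b\in A\cap B_1$, and $\beta$ a root or zero, the $\g_\beta$-component of $F(ba,g)-F(a,g)$ is $O(e^{-\beta(a)})$. So the $\operatorname{Lie}(N)$-component of $F(e^{tH},g)$ converges as $t\to\infty$, uniformly in $g$. Call its limit $\zeta(g)$. Summing the same bound along the segment from $e^{tH}$ to $e^{tH'}$ shows that $\zeta$ does not depend on $H$. Summing it along the ray gives
\begin{equation}\label{expansion}
S(e^{tH}g)=\Ad(e^{tH})\zeta(g)+O(1+t),
\end{equation}
locally uniformly in $g$. It therefore suffices to find $s$ with $\zeta(g)\equiv\Ad(g)s$ modulo $\mathfrak p^-\otimes\mathcal B$, for all $g$.

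The functions $g\mapsto\Ad(g)X\bmod\mathfrak p^-$, for $X\in\g$, form a finite dimensional space. The vector $X$ can be recovered linearly from their values at finitely many fixed points of $G$. So, by composing with linear functionals, we may assume $\mathcal B=\R$. Replacing $S(g)$ by $\int\varphi(h)S(gh)\,dh$ preserves the hypothesis and has the same effect on $\zeta$. Letting $\varphi$ run through a smooth approximate identity, we may also assume that $\zeta$ is smooth.

Suppose $e^{tH}he^{-tH}$ and $h$ stay in a bounded set. Comparing \eqref{expansion} at $g$ and at $hg$, we get
\begin{equation}\label{compare}
\Ad(e^{tH})\big(\zeta(hg)-\Ad(h)\zeta(g)\big)=O(1+t).
\end{equation}
For fixed $h\in P^-$, this gives $\zeta(hg)\equiv\Ad(h)\zeta(g)$ modulo $\mathfrak p^-$. So $\zeta$ defines a smooth vector field on $P^-\backslash G$. Its value at $P^-g$ is the velocity of $P^-\exp(x\zeta(g))g$ at $x=0$.

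Let $\alpha$ be a simple root and let $X\in\g_\alpha$. Choose $H$ with $\alpha(H)=1$ and with all other simple roots equal to $2$ on $H$. Then $\beta(H)\geq2$ for every positive root $\beta\neq\alpha$. Apply \eqref{compare} with $h=\exp(xX)$ and $x=e^{-t}$. For these $\beta$, the $\g_\beta$-component of $\zeta(hg)-\Ad(h)\zeta(g)$ is $O(x^2|\log x|)$ as $x\to0$. Hence
\[
\frac{d}{dx}\Big|_{x=0}\zeta(\exp(xX)g)-[X,\zeta(g)]\in\g_\alpha+\mathfrak p^- .
\]
This says that the bracket of our vector field with any section of $\mathcal D_\alpha$ is a section of $\mathcal D_\alpha$. So its flow preserves every $\mathcal D_\alpha$. By Theorem \ref{contact} it is induced by some $s\in\g$, which means that $\zeta(g)\equiv\Ad(g)s$.
\end{proof}

\subsection{An integrable invariant connection}

Let the action be $C^1$, and write $X_M$ for the vector field generated by $X\in\g$.

\begin{proposition}\label{connection}
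There is a $\g$-valued $1$-form $\omega$ on $M$, with $L^1$ coefficients, such that $\omega(X_M)=X$ for all $X\in\g$, and $h^*\omega=\Ad(h)\omega$ almost everywhere for each $h\in G$.
\end{proposition}

\begin{proof}
Choose a continuous $\g$-valued form $\omega_0$ with $\omega_0(X_M)=X$. Choose a continuous norm $|\cdot|_\perp$ on the normal line bundle of the orbits, and a bounded Borel vector field $Y_0$ with $\omega_0(Y_0)=0$ and $|Y_0|_\perp=1$. The norm, together with Lebesgue measure on $\g$, defines a volume on $M$. Since $\det\Ad(g)=1$, the Jacobian of $g$ is $|Dg\,Y_0|_\perp$. Thus
\[
\int_M|Dg\,Y_0|_\perp=\operatorname{vol}(M)\qquad\text{for all }g\in G.
\]

Define $S(g)\in\g\otimes L^1(M)$ by $S(g)(z)=\omega_0(D_zg\,Y_0(z))$. The form $h^*\omega_0-\Ad(h)\omega_0$ vanishes along the orbits. So for $h\in B_1$ we have the pointwise bound
\[
|S(hg)-\Ad(h)S(g)|\leq C\,|Dg\,Y_0|_\perp .
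\]
Hence Lemma \ref{linear} applies with $\mathcal B=L^1(M)$, and gives an integrable function $s:M\to\g$. Put $Y(z)=Y_0(z)-s(z)_M(z)$. For each $g$, and $H$ as in the lemma,
\begin{equation}\label{slow}
\|\omega_0(D(e^{tH}g)\,Y)\|_{L^1}=O(1+t).
\end{equation}

Fix $h\in G$, and write
\[
D_zh\,Y(z)=j(z)\,Y(hz)+\xi(z)_M(hz),
\]
where $j$ is a bounded function and $\xi:M\to\g$ is measurable. Apply $\omega_0\circ D(e^{tH}g)$, and use \eqref{slow} for $gh$ and for $g$. We get $\|\Ad(e^{tH}g)\xi\|_{L^1}=O(1+t)$. So $\Ad(g)\xi\in\mathfrak p^-$ almost everywhere. As $g$ is arbitrary, $\xi=0$ almost everywhere. Thus the line field spanned by $Y$ is invariant. The form defined by $\omega(X_M)=X$ and $\omega(Y)=0$ has the required properties.
\end{proof}

\subsection{End of the proof}

Let the action be $C^r$, with $r\geq1$, and let $\sigma$ be a $C^r$ arc transverse to the orbits. By Proposition \ref{connection} and Fubini's theorem, the pullback of $\omega$ under $(g,t)\mapsto g\sigma(t)$ is
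\[
dg\,g^{-1}+\Ad(g)\,b_\sigma(t)\,dt,
\]
for a locally integrable $\g$-valued function $b_\sigma$. The linear equation $c^{-1}c'=-b_\sigma$ has a unique locally absolutely continuous $G$-valued solution for each initial value. Consider all the transversals $c\sigma$ obtained in this way. They satisfy (H1) and (H2).

Suppose two of them, $c_1\sigma_1$ and $c_2\sigma_2$, pass through the same point. After a $C^r$ reparametrization we may assume that they do so at $t=0$, and that $\sigma_2=\gamma\sigma_1$ near $0$ for a $C^r$ path $\gamma$ in $G$. Then
\[
b_{\sigma_2}=\gamma'\gamma^{-1}+\Ad(\gamma)\,b_{\sigma_1}.
\]
So $c_2\gamma$ solves the equation for $\sigma_1$. We can choose $\gamma$ with $\gamma(0)=c_2(0)^{-1}c_1(0)$, and then uniqueness gives $c_2\gamma=c_1$ near $0$. This proves (H3).

By Proposition \ref{induced}, $M=(G\times T)/\Gamma$ for a circle $T$ and a cocompact lattice $\Gamma$. The reparametrizations above are $C^r$. So the parameters $t$ define a $C^r$ structure on $T$, and $\Gamma$ acts on $T$ by $C^r$ diffeomorphisms. This proves part (1). If $r\geq2$, the action on $T$ has finite image by Theorem \ref{circle}(3). Lemma \ref{cover} then completes the proof of part (2). \qed

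\section{Consequences for parabolic subgroups and for foliations}

The first consequence extends the last theorem of \cite{AS26}, and is deduced in the same way.

\begin{theorem}
Let $Q$ be a proper parabolic subgroup of $G$. If $G$ is simple of higher rank, then $Q$ has no continuous locally free codimension one action on a closed topological manifold. If $G$ has Property (T), then $Q$ has no such action of class $C^2$.
\end{theorem}

\begin{proof}
Let $Q\acts W$ be such an action. Then $G$ acts locally freely, with codimension one, on each component of $(G\times W)/Q$. By Theorem \ref{classification} or Theorem \ref{kazhdan}, this action preserves a probability measure. Its image in $G/Q$ would be a $G$-invariant probability measure, and there is none.
\end{proof}

\begin{corollary}
Let $\mathcal X$ be an irreducible symmetric space of noncompact type and rank at least two. Let a closed manifold $W$ carry a $C^0$ foliation of codimension one with smooth leaves, and a leafwise Riemannian metric locally isometric to $\mathcal X$. Assume that the leafwise derivatives of the transition maps and of the metric are continuous. Then every leaf is compact.
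\end{corollary}

\begin{proof}
Let $M$ be the space of Riemannian coverings from $\mathcal X$ onto leaves. Such a covering is determined by its derivative at a base point, which can be any linear isometry preserving the curvature tensor. So $M$ is a principal bundle over $W$ whose group is the compact stabilizer of the base point. The identity component $G$ of the isometry group of $\mathcal X$ acts on $M$ by precomposition. This action is continuous, locally free and of codimension one, and its orbits project onto the leaves. Apply Theorem \ref{classification} to each component of $M$.
\end{proof}

\end{document}
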